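\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\U}{\mathbb U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Dislocation walls as exact ground states]{Selection of dislocation walls through
discreteness of the Burgers vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study configurations of least energy for finitely many edge dislocations in a linearly
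elastic plane. The conjecture that dislocations of one sign line up in a wall has been
proved in the mean-field limit by Mora, Rondi and Scardia. We prove it for every number of
dislocations: the minimizer of their discrete energy is unique, lies on the vertical axis,
and consists of the rescaled zeros of a Hermite polynomial. For a confinement $|z|^p$,
all minimizers are walls for every number of dislocations if and only if $p\le2$.

We then consider a periodic strip with prescribed total Burgers vector, which models a
symmetric tilt boundary. We show that the equally spaced wall of Read and Shockley is the
unique ground state, for every period and also when dislocations of both signs may be
created, provided that the core energy exceeds an explicit universal constant. Under a
stronger condition, logarithmic in the tilt angle, the same holds among dislocations with
arbitrary lattice Burgers vectors. The wall also emerges when dislocations are nucleated
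one at a time by incremental minimization.
\end{abstract}

\section{Introduction}

Edge dislocations of one sign are observed to arrange themselves in walls perpendicular to
their Burgers vector. Since the work of Read and Shockley \cite{RS}, the equally spaced wall
has been the standard model of a small-angle grain boundary, and its energy is the source of
the $\theta|\log\theta|$ law for the dependence on the tilt angle $\theta$. In that
computation the arrangement is postulated. Showing that it has less energy than every other
arrangement is a crystallization problem in two dimensions, for an interaction that is
singular, anisotropic and of long range.

For a tilt boundary, a description by densities cannot answer this question. Every density
of dislocations that is constant along the boundary is free of stress, however widely it is
spread across the boundary. A sharp wall can therefore be selected only by the fact that
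dislocations come in indivisible units.

Olbermann and Sch\"onberger \cite{OS} recently isolated a selection mechanism of this kind
in amorphous plasticity. They let the plastic strain change only by localized events of a
fixed size. They show that each event off a certain line is inferior to an event on it, and
obtain a shear band by induction. Our objective is to determine the
ground states of dislocation systems. The comparison in \cite{OS} is largely made one
interaction at a time. This fails for dislocations, because moving two of them onto a common
vertical line can make their interaction arbitrarily large. We show that a similar comparison
holds after averaging over all \emph{oblique} projections onto that line.

\subsection*{Contributions of the paper}
Our first result (Theorem~\ref{th:plane}) concerns $n$ dislocations of one sign in the
plane, subject to the confinement $|z|^p$. For $0<p\le2$ and every $n$, each minimizer is a
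wall. For $p=2$, which is the energy of \cite{MRS}, we identify the unique minimizer and
bound the width of any configuration by its excess energy. For $p>2$ and large $n$, no wall
is a minimizer (Theorem~\ref{th:sharp}).

In a periodic strip, the equally spaced wall is the unique ground state among dislocations
of one sign, for arbitrary elastic anisotropy (Theorem~\ref{th:periodic}). Constrained
incremental minimization in the sense of \cite{OS} builds a single wall, and passes through
the ground state whenever the number of dislocations is a power of two
(Theorem~\ref{th:cascade}).

Our main result on tilt boundaries (Theorem~\ref{th:main}) prescribes only the total Burgers
vector. The number, positions and Burgers vectors of the dislocations are free, subject to a
hard core. In an isotropic medium with one slip system, the Read--Shockley wall is the unique
minimizer for every angle and every period as soon as the core energy exceeds
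$\frac34+\frac\pi8$. Some such condition is needed, since the statement is false below
$\frac12$. With arbitrary lattice Burgers vectors we reach the same conclusion, again for
every period, if the core energy exceeds $\frac74+\frac\pi8+\frac14|\log\theta|$. We do not
know whether the logarithm can be removed, and we do not treat asymmetric boundaries.

\subsection*{Relation to literature}
The closest earlier result is that of Mora, Rondi and Scardia \cite{MRS}. They prove that
the mean-field limit of the energy with quadratic confinement is minimized by the semicircle
law on the vertical axis. This describes the empirical measures as $n\to\infty$, but does not
place any dislocation of a finite minimizer on the axis. Later work on anisotropic kernels,
from the ellipse law \cite{CMMRSV} to the recent regularity theory in \cite{BX}, also
concerns measures. To our knowledge, the problem for finite $n$ has remained open.

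For grain boundaries, Lauteri and Luckhaus \cite{LL} obtained the Read--Shockley scaling
up to multiplicative constants in a nonlinear model. Fortuna, Garroni and Spadaro \cite{FGS}
derived a limiting surface energy with this scaling. Giuliani and Theil \cite{GT} computed
the energy of a periodic wall in a lattice model. These works do not identify the optimal
arrangement. We do so in the classical linear model of point dislocations with a core energy
\cite{HL,NH}.

Several of our tools are borrowed. Carrillo and Shu \cite{CS} decomposed anisotropic kernels
into one-dimensional ones in their study of the mean-field problem, and
Lemma~\ref{le:projection} is an identity of that type. The one-dimensional minimizers go
back to Stieltjes, see \cite[\S6.7]{Sz}. The optimality of equal spacing for convex
interactions on a line is classical \cite{Hu}, as is the representation of convex kernels by
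triangle functions. Smoothing an interaction inside a hard core is an idea of Onsager
\cite{On}. For Theorem~\ref{th:main} we construct a smoothing that changes nothing outside
the core and keeps every projection convex. Integrality of the Burgers vectors can then be
used at all length scales at once.

\subsection*{Outline}
Section~\ref{sec:setup} introduces the interactions and the projection identity.
Section~\ref{sec:plane} treats the whole plane, and Section~\ref{sec:strip} treats
dislocations of one sign in a periodic strip. Section~\ref{sec:general} admits arbitrary
Burgers vectors. The smoothed kernel is constructed in Appendix~\ref{sec:kernel}.

\subsection*{Notation}
Points are written $z=(x,y)$ and identified with $x+iy$ when convenient. We put
$\xi^\perp=(-\xi_2,\xi_1)$ and $\hat f(\xi)=\int f(z)e^{-i\xi\cdot z}\dd z$. The fractional
part of $s$ is $\{s\}$.

\section{Set-up with discrete dislocations}\label{sec:setup}

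In an isotropic medium and in suitable units, edge dislocations with Burgers vectors
$b,b'\in\R^2$ at relative position $z$ have the interaction energy $b\cdot\V(z)b'$, where
\[
\V(z)=-\log|z|\,I+\frac{z\otimes z}{|z|^2},
\]
see \cite{HL,NH}. For $b=b'=e_1$ this is
\[
V(z)=-\log|z|+\frac{x^2}{|z|^2}.
\]
A \emph{wall} is a configuration that lies on one vertical line.

On the periodic strip $\mathcal C_L=\R\times(\R/L\Z)$, the interaction is obtained by summing
over periodic images. With $\zeta=\pi z/L$, the result is the symmetric matrix $\W$ given by
\begin{equation}\label{eq:W}
\begin{aligned}
\W_{11}&=-\log|2\sinh\zeta|+\frac{\pi x}{L}\Re\coth\zeta,\qquad
\W_{12}=-\frac{\pi x}{L}\Im\coth\zeta,\\
\W_{22}&=-\log|2\sinh\zeta|-\frac{\pi x}{L}\Re\coth\zeta+1 .
\end{aligned}
\end{equation}
The additive constants are fixed so that
\begin{equation}\label{eq:near0}
\W(z)-\V(z)\to\log\frac{L}{2\pi}\,I\qquad\text{as }z\to0 .
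\end{equation}
We write $W=\W_{11}$ and $\ell(t)=W(0,t)=-\log|2\sin(\pi t/L)|$.

For $T\in\R$, the map $z\mapsto y-Tx$ projects onto the vertical axis along lines of
slope $T$. We average over slopes with the probability density
\[
\varrho_0(T)=\frac{2}{\pi(1+T^2)^2},\qquad \av{f(T)}=\int_\R f(T)\varrho_0(T)\dd T .
\]

\begin{lemma}[Oblique projections]\label{le:projection}
It holds that
\[
V(z)=\av{-\log|y-Tx|},\qquad W(z)=\av{\ell(y-Tx)},\qquad |z|^2=\av{(y-Tx)^2}.
\]
\end{lemma}

\begin{proof}
The last identity follows from $\av T=0$ and $\av{T^2}=1$. The first two are clear when
$x=0$, so let $x\ne0$. The Poisson kernel $P_s(T)=s/(\pi(s^2+T^2))$ satisfies
$\varrho_0=(1-\partial_s)P_s|_{s=1}$. Poisson's formula gives
\begin{align*}
\int_\R P_s(T)\log|y-Tx|\dd T&=\tfrac12\log(y^2+s^2x^2),\\
\int_\R P_s(T)\,\ell(y-Tx)\dd T&=-\log\Big|2\sinh\frac{\pi(sx+iy)}{L}\Big|
+\frac{\pi s|x|}{L}.
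\end{align*}
Apply $1-\partial_s$ to both lines and set $s=1$.
\end{proof}

Since $\ell$ has mean zero, so does $W(x,\cdot)$ for each $x$. This is the degeneracy
described in the introduction: every density that depends only on $x$ has zero energy.

\begin{remark}[Anisotropic media]\label{rem:aniso}
For a general positive definite compliance tensor $\mathbb S$, the Fourier transform of the
interaction of two dislocations with Burgers vector $e_1$ is proportional to
$\xi_2^2/P(\xi)$, where
$P(\xi)=\mathbb S(\xi^\perp\otimes\xi^\perp):(\xi^\perp\otimes\xi^\perp)$.
Substituting $\xi_1=-T\xi_2$ shows that the interaction on $\mathcal C_L$ is a positive
multiple of
\begin{equation}\label{eq:Wrho}
W^\varrho(z)=\int_\R\ell(y-Tx)\,\varrho(T)\dd T,
\end{equation}
with the probability density $\varrho$ proportional to $1/P(-T,1)$. In
Section~\ref{sec:strip} we allow any probability density $\varrho$.
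\end{remark}

\section{Formation of walls in the whole plane}\label{sec:plane}

For $p>0$ and $z_1,\dots,z_n\in\R^2$, we consider
\[
w_n(z_1,\dots,z_n)=\frac1{n^2}\sum_{i\ne j}V(z_i-z_j)+\frac1n\sum_{i}|z_i|^p,
\]
with $V(0)=+\infty$. Its restriction to the vertical axis is the energy of a logarithmic gas,
\[
w_n^{\rm ax}(t)=-\frac1{n^2}\sum_{i\ne j}\log|t_i-t_j|+\frac1n\sum_i|t_i|^p,
\qquad t\in\R^n .
\]

\begin{theorem}\label{th:plane}
Let $n\in\N$ and $0<p\le2$. The minimizers of $w_n$ are exactly the configurations
$z_i=(0,t_i)$ in which $t$ minimizes $w_n^{\rm ax}$.

If $p=2$, the minimizer is unique up to relabeling and is given by $z_i=(0,h_i/\sqrt n)$,
where $h_1,\dots,h_n$ are the zeros of the Hermite polynomial $H_n$. In this case every
configuration satisfies
\begin{equation}\label{eq:width}
\frac1n\sum_ix_i^2\le40\gamma+22\sqrt\gamma,\qquad
\gamma:=w_n(z_1,\dots,z_n)-\min w_n .
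\end{equation}
\end{theorem}

\begin{proof}
The function $w_n^{\rm ax}$ is lower semicontinuous. It is coercive because
$\log|s-t|\le\log(1+|s|)+\log(1+|t|)$. Hence its set $M$ of minimizers is nonempty and
bounded. Write $\mathbf x=(x_i)_i$ and $\mathbf y=(y_i)_i$. Jensen's inequality and
Lemma~\ref{le:projection} give $\av{|y-Tx|^p}\le|z|^p$, and therefore
\begin{equation}\label{eq:compare}
w_n(z_1,\dots,z_n)\ge\av{w_n^{\rm ax}(\mathbf y-T\mathbf x)}\ge\min w_n^{\rm ax}.
\end{equation}
The lower bound is attained by placing an element of $M$ on the axis. Conversely, a minimizer
of $w_n$ must have $\mathbf y-T\mathbf x\in M$ for almost every $T\in\R$. Since $M$ is bounded,
this forces $\mathbf x=0$ and $\mathbf y\in M$.

Now let $p=2$. On $\{t_1<\dots<t_n\}$ the logarithmic part of $w_n^{\rm ax}$ is convex.
There is thus a unique ordered minimizer $t^*$, characterized by
\[
\sum_{j\ne i}\frac1{t_i^*-t_j^*}=nt_i^*\qquad\text{for all }i.
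\]
The equation $H_n''-2hH_n'+2nH_n=0$ shows that $t_i^*=h_i/\sqrt n$ solves this system.
Multiplying by $t_i^*$ and summing gives $|t^*|^2=(n-1)/2$. By the same convexity,
\[
w_n^{\rm ax}(t)-w_n^{\rm ax}(t^*)\ge\frac1n|t-t^*|^2\ge\frac1n\big(|t|-|t^*|\big)^2
\]
for ordered $t$. The inequality between the outer terms is invariant under relabeling, so it
holds for all $t$.

Put $f(T)=|\mathbf y-T\mathbf x|/\sqrt n$ and $c=|t^*|/\sqrt n\le1$. Then \eqref{eq:compare}
gives $\av{(f-c)^2}\le\gamma$. Since $\varrho_0\ge1/40$ on $[-1,2]$, we obtain
$\int_{-1}^2(f-c)^2\dd T\le40\gamma$. The quadratic polynomial $g=f^2-c^2$ satisfies
$g(T+1)-2g(T)+g(T-1)=2|\mathbf x|^2/n$. Integrating over $T\in[0,1]$ yields
\[
\frac{|\mathbf x|^2}{n}\le\int_{-1}^2|g|\dd T
\le\int_{-1}^2\big((f-c)^2+2|f-c|\big)\dd T\le40\gamma+2\sqrt{120\gamma},
\]
which proves \eqref{eq:width}.
\end{proof}

\begin{remark}
The theorem also holds for the kernels $-\log|z|+\alpha x^2/|z|^2$ with $\alpha\ge1$, since
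they dominate $V$ and agree with it on the axis. For $0\le\alpha<1$ and $p=2$, the mean-field
minimizer fills an ellipse \cite{CMMRSV}.
\end{remark}

The restriction on $p$ is sharp.

\begin{theorem}\label{th:sharp}
If $p>2$, then for all sufficiently large $n$ no minimizer of $w_n$ is a wall.
\end{theorem}

\begin{proof}
Translating a wall horizontally to the axis does not increase $w_n$. It therefore suffices to
prove $\min w_n<\min w_n^{\rm ax}$ for large $n$. For probability measures on $\R^2$, set
\[
\mathcal J(\mu)=\iint V(z-z')\dd\mu(z)\dd\mu(z')+\int|z|^p\dd\mu(z).
\]
We use the following facts from \cite[Theorems III.1.3 and IV.5.1]{ST}. Among measures on the
vertical axis, $\mathcal J$ has a unique minimizer $\mu_p$, and
$\liminf_n\min w_n^{\rm ax}\ge\mathcal J(\mu_p)$. The measure $\mu_p$ has a bounded density
and its support is an interval $[-a,a]$. Its potential $u(t)=-\int\log|t-s|\dd\mu_p(s)$
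satisfies $2u(t)+|t|^p=c$ on $[-a,a]$ for a constant $c$.

Fix $y\in(0,a)$. The function $u$ is continuous, is smooth near $y$, and grows
logarithmically. By Lemma~\ref{le:projection} and dominated convergence,
\[
V*\mu_p(x,y)=\av{u(y-Tx)}=u(y)+\tfrac12u''(y)x^2+o(x^2)\qquad\text{as }x\to0 .
\]
Since $2u''(y)=-p(p-1)y^{p-2}$, it follows that
\[
2V*\mu_p(x,y)+|z|^p=c-\tfrac12p(p-2)y^{p-2}x^2+o(x^2).
\]
The left-hand side is thus less than $c$ on a small disc away from the axis. Let $\lambda$ be
the uniform probability measure on that disc. For small $s>0$, the measure
$\mu=(1-s)\mu_p+s\lambda$ satisfies $\mathcal J(\mu)<\mathcal J(\mu_p)$. Choosing
$z_1,\dots,z_n$ independently with law $\mu$ and taking expectations gives
$\limsup_n\min w_n\le\mathcal J(\mu)$, which finishes the proof.
\end{proof}

\section{Formation of walls in a periodic strip}\label{sec:strip}

Throughout this section, $W^\varrho$ is given by \eqref{eq:Wrho} for an arbitrary probability
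density $\varrho$. The isotropic case is $\varrho=\varrho_0$. We call $N$ points in
$\mathcal C_L$ a \emph{regular wall} if, up to translation and relabeling, they are $(0,jL/N)$
for $j=1,\dots,N$.

\subsection{Ground states}

\begin{theorem}\label{th:periodic}
For all $z_1,\dots,z_N\in\mathcal C_L$, it holds that
\[
\sum_{i\ne j}W^\varrho(z_i-z_j)\ge-N\log N,
\]
with equality if and only if the points form a regular wall.
\end{theorem}

\begin{proof}
For $t\in\R^N$, put $\omega_j=e^{2\pi it_j/L}$. Hadamard's inequality for the Vandermonde
matrix $(\omega_j^{k-1})_{j,k}$ gives $\prod_{i\ne j}|\omega_i-\omega_j|\le N^N$, that is,
\[
\sum_{i\ne j}\ell(t_i-t_j)\ge-N\log N.
\]
Equality holds exactly when the rows are orthogonal, which means that the $t_j$ are equally
spaced modulo $L$. We apply this to $t_j=y_j-Tx_j$ and integrate against $\varrho$.

If equality holds after integration, then $y_i-y_j-T(x_i-x_j)\in(L/N)\Z$ for all $i,j$ and
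all $T$ in a set of positive measure. Hence $x_i=x_j$, and the $y_j$ are equally spaced.
\end{proof}

\subsection{Successive nucleation}

We now consider the analogue of the cascades in \cite{OS}. A state is a measure
$\mu=\sum_{j\le k}\delta_{z_j}$, and the admissible increments are
$\mathcal I=\{0\}\cup\{\delta_z\mid z\in\mathcal C_L\}$. An increment changes the sum of
energy and dissipation by
\[
\mathcal F_\mu(0)=0,\qquad \mathcal F_\mu(\delta_z)=\sum_{j\le k}W^\varrho(z-z_j)-\tau .
\]
The constant $\tau$ is the work of the load minus the self-energy and the dissipation of one
event. We assume $\tau>0$, so that a first nucleation is favorable. Let $\mathcal B_k$ be the
set of states reached from $\mu=0$ by $k$ successive minimizing increments.

Recall that $(\omega_j)_j$ is a \emph{Leja sequence} on the unit circle if each
$\omega_{k+1}$ maximizes $\prod_{j\le k}|\omega-\omega_j|$ over that circle.

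\begin{theorem}\label{th:cascade}
For every $k\in\N$,
\[
\mathcal B_k=\Big\{\sum_{j=1}^k\delta_{(x_0,y_j)}\ \Big|\ x_0\in\R,\
(e^{2\pi iy_j/L})_j\text{ is a Leja sequence}\Big\}.
\]
If $k$ is a power of two, then $\mathcal B_k$ is the set of regular walls with $k$ points.
\end{theorem}

\begin{proof}
The case $k=1$ is clear. We proceed by induction and take $\mu\in\mathcal B_k$, with $x_0=0$
after a translation. Put $u(t)=\sum_{j\le k}\ell(t-y_j)$. Then
\[
\mathcal F_\mu(\delta_{(x,y)})=\int_\R u(y-Tx)\varrho(T)\dd T-\tau .
\]
The function $u$ has mean zero and attains its minimum at finitely many points modulo $L$.
For $x\ne0$ the integral is therefore strictly larger than $\min u$, while for $x=0$ it equals
$u(y)$. Moreover, $\min u-\tau<0$, so the zero increment is not minimizing. The minimizing
increments are thus the $\delta_{(0,y)}$ with $u(y)=\min u$. This is the Leja condition.

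The last assertion is a known property of Leja sequences \cite{BC}, whose proof we recall.
Suppose that the first $M$ terms of every Leja sequence are the $M$-th roots of unity
multiplied by $\omega_1$, and let $\omega_1=1$. These terms contribute the factor
$|\omega^M-1|$, which is maximal exactly on $S=\{\omega^M=-1\}$. Hence $\omega_{M+1}\in S$.
Suppose that $\omega_{M+1},\dots,\omega_{M+l}$ is the beginning of a Leja sequence, with
$l<M$. By hypothesis, all maximizers of $\prod_{j\le l}|\omega-\omega_{M+j}|$ lie in $S$, so
they are exactly the maximizers of the full product. It follows that
$\omega_{M+1},\dots,\omega_{2M}$ is the beginning of a Leja sequence and exhausts $S$. This
proves the property for $2M$.
\end{proof}

\section{Optimality among arbitrary Burgers vectors}\label{sec:general}

We return to the isotropic medium. Let $\Lambda\subset\R^2$ be a lattice in which $e_1$ is a
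shortest nonzero vector, such as the square or the triangular lattice. Fix $N\in\N$, a spacing
$d>0$, the period $L=Nd$, and a core size $0<\eps\le d$. The core size plays the role of the
atomic distance, so the tilt angle is $\theta=\eps/d$.

A configuration is a finite family $X=(z_i,b_i)_i$ in
$\mathcal C_L\times(\Lambda\setminus\{0\})$. It is \emph{admissible} if
\[
\operatorname{dist}(z_i,z_j)\ge\eps\quad\text{for }i\ne j,\qquad\sum_ib_i=Ne_1 .
\]
Given a core energy $\kappa\in\R$, its energy is
\begin{equation}\label{eq:H}
H(X)=\frac12\sum_{i\ne j}b_i\cdot\W(z_i-z_j)b_j
+\Big(\frac12\log\frac{L}{2\pi\eps}+\kappa\Big)\sum_i|b_i|^2 .
\end{equation}
By \eqref{eq:near0}, this is the periodic version of the planar model with interaction
$\V(z/\eps)$ and core energy $\kappa|b|^2$. The \emph{Read--Shockley wall} is the regular wall
of $N$ dislocations with $b_i=e_1$. By Theorem~\ref{th:periodic}, its energy is
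\[
H_*=N\Big(\frac12\log\frac{1}{2\pi\theta}+\kappa\Big).
\]

\begin{theorem}\label{th:main}
Let $\kappa_0=\frac34+\frac\pi8$. Every admissible configuration satisfies
\begin{equation}\label{eq:main}
H(X)\ge H_*+(\kappa-\kappa_0)\Big(\sum_i|b_i|^2-N\Big)
-\frac m2\Big(1+\frac14|\log\theta|\Big),
\end{equation}
where $m$ is the number of indices with $b_i\notin\Z e_1$. In particular, for every $N$ and up
to translation, the Read--Shockley wall is the unique minimizer of $H$
\begin{enumerate}
\item[(i)] among admissible configurations with all $b_i\in\Z e_1$, if $\kappa>\kappa_0$;
\item[(ii)] among all admissible configurations, if
$\kappa>\kappa_0+1+\frac14|\log\theta|$.
\end{enumerate}
\end{theorem}

\begin{remark}
Adding a pair with Burgers vectors $\pm e_1$ at horizontal distance $\eps$, far from the wall,
changes $H$ by at most $2\kappa-1+o(1)$. The wall is therefore not a minimizer if
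$\kappa<\frac12$. For comparison, $\kappa_0\approx1.14$.
\end{remark}

The proof has two parts. We first bound $H$ below by an average of charge fluctuations in
oblique strips. We then bound these fluctuations using the integrality of the charges.

\subsection{Reduction to one dimension}

For points $t_i\in\R/L\Z$ with real charges $q_i$ of sum $N$, we define
\begin{equation}\label{eq:v}
Q_r(t)=\sum_iq_i\,\#\{j\in\Z\mid t<t_i+jL\le t+r\},\qquad
v(r)=\int_0^L\Big(Q_r(t)-\frac rd\Big)^2\dd t .
\end{equation}
The mean of $Q_r$ is $r/d$, so Parseval's identity gives
\begin{equation}\label{eq:parseval}
v(r)=\frac1L\sum_{k\ne0}\frac{2(1-\cos kr)}{k^2}\Big|\sum_iq_ie^{-ikt_i}\Big|^2 .
\end{equation}
Here and below, $k$ ranges over $(2\pi/L)\Z$. For $N$ equally spaced unit charges, $v$ equals
\[
v_*(r)=L\{r/d\}\big(1-\{r/d\}\big).
\]
Given an admissible configuration and a slope $T$, we let $v_T$ be the function \eqref{eq:v}
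associated with
\[
t_i=y_i-Tx_i,\qquad q_i=b_i\cdot(1,T).
\]

Let $\psi$ be the kernel of Lemma~\ref{le:kernel}, and put $\psi_a(t)=\psi(t/a)-\log a$ for
$a>0$. Its second derivative on $(0,\infty)$ is the finite positive measure
\begin{equation}\label{eq:nu}
\nu_a=\frac{\pi}{\sqrt2\,a}\,\delta_{a/\sqrt2}+J_a(r)\mathbf 1_{r>a}\dd r,\qquad
J_a(r)=\frac{1}{r^2}\,\frac{\sqrt{1-a^2/r^2}}{1-a^2/(2r^2)}\le\frac1{r^2}.
\end{equation}
By Lemma~\ref{le:kernel}(i), its Fourier transform away from the origin is
\begin{equation}\label{eq:psihat}
\hat\psi_a(s)=\int_0^\infty\frac{2(1-\cos sr)}{s^2}\dd\nu_a(r)=a\hat\psi(as)\ge0 .
\end{equation}

\begin{lemma}\label{le:reduction}
With $a(T)=\eps\sqrt{1+T^2}$, every admissible configuration satisfies
\[
H(X)\ge\frac12\av{\int_0^\infty v_T\dd\nu_{a(T)}}+(\kappa-\kappa_0)\sum_i|b_i|^2 .
\]
Equality holds if all $b_i$ are parallel to $e_1$.
\end{lemma}

\begin{proof}
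\emph{Step 1: Smoothing inside the core.} With $\eta=(\cos\phi,\sin\phi)$, define
\[
\V^\eps(z)=\frac1\pi\int_0^{2\pi}\eta^\perp\otimes\eta^\perp\,\psi_\eps(\eta\cdot z)\dd\phi
-\Big(\log2-\frac12\Big)I .
\]
We have $\eta^\perp\otimes\eta^\perp=\frac12(I-R_\phi)$, where $R_\phi=2\eta\otimes\eta-I$ has
entries $\pm\cos2\phi$ and $\sin2\phi$. Only the angular modes of order $0$ and $2$ of
$\psi_\eps(\eta\cdot z)$ contribute to the integral. For $|z|\ge\eps$,
Lemma~\ref{le:kernel}(iii) therefore gives
\[
\V^\eps(z)=-\log\frac{|z|}2\,I+\frac12R_{\arg z}-\Big(\log2-\frac12\Big)I=\V(z).
\]
By Lemma~\ref{le:kernel}(ii), $\V^\eps(0)=(2\kappa_0-\log\eps)I$.

Thus $\U=\V^\eps-\V$ is integrable and vanishes for $|z|\ge\eps$. The kernel
\[
\W^\eps=\W+\sum_{j\in\Z}\U(\cdot+jLe_2)
\]
is continuous on $\mathcal C_L$ and agrees with $\W$ at distance at least $\eps$ from the
origin. Since $L\ge\eps$, \eqref{eq:near0} shows that
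$\W^\eps(0)=\big(\log\frac L{2\pi\eps}+2\kappa_0\big)I$. Consequently,
\begin{equation}\label{eq:Hsmooth}
H(X)=\frac12\sum_{i,j}b_i\cdot\W^\eps(z_i-z_j)b_j+(\kappa-\kappa_0)\sum_i|b_i|^2 .
\end{equation}

\emph{Step 2: Fourier representation.} The function $z\mapsto\psi_\eps(\eta\cdot z)$ has Fourier
transform $2\pi\hat\psi_\eps(\eta\cdot\xi)\delta(\eta^\perp\cdot\xi)$. Integrating in $\phi$,
and doing the same for $-\log|t|$ in place of $\psi_\eps$, we find for $\xi\ne0$ that
\[
\hat\V^\eps(\xi)=4\hat\psi_\eps(|\xi|)\frac{\xi^\perp\otimes\xi^\perp}{|\xi|^3},\qquad
\hat\V(\xi)=4\pi\frac{\xi^\perp\otimes\xi^\perp}{|\xi|^4}.
\]
Expanding \eqref{eq:W} in geometric series shows that the Fourier coefficient of
$\W(x,\cdot)$ at $k\ne0$ is
\[
\frac{\pi e^{-|kx|}}{L|k|}\begin{pmatrix}1+|kx|&-ikx\\-ikx&1-|kx|\end{pmatrix}
=\frac1{2\pi L}\int_\R\hat\V(\xi_1,k)e^{i\xi_1x}\dd\xi_1 .
\]
The coefficient at $k=0$ is $(1-2\pi|x|/L)\,e_2\otimes e_2$. Since $\sum_ib_i\cdot e_2=0$, its
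quadratic form on the configuration is also represented by $\hat\V(\xi_1,0)$. Adding the
periodization of $\U$, whose transform is $\hat\V^\eps-\hat\V$, we obtain with
$\xi=(\xi_1,k)$
\[
\sum_{i,j}b_i\cdot\W^\eps(z_i-z_j)b_j
=\frac2{\pi L}\sum_k\int_\R\frac{\hat\psi_\eps(|\xi|)}{|\xi|^3}
\Big|\sum_i(\xi^\perp\cdot b_i)e^{-i\xi\cdot z_i}\Big|^2\dd\xi_1 .
\]
The right-hand side converges absolutely, because $\hat\psi_\eps(s)=O(s^{-2})$ at infinity and
$\hat\psi_\eps(s)=O(1/|s|)$ at the origin.

The term $k=0$ is nonnegative, and it vanishes if all $b_i$ are parallel to $e_1$. For $k\ne0$
we substitute $\xi=k(-T,1)$. Then $\xi\cdot z_i=kt_i$ and $\xi^\perp\cdot b_i=-kq_i$, while
$\hat\psi_\eps(|\xi|)=(1+T^2)^{-1/2}\hat\psi_{a(T)}(k)$ by \eqref{eq:psihat}. The terms with
$k\ne0$ thus add up to
\[
\av{\frac1L\sum_{k\ne0}\hat\psi_{a(T)}(k)\Big|\sum_iq_ie^{-ikt_i}\Big|^2}
=\av{\int_0^\infty v_T\dd\nu_{a(T)}},
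\]
where we used \eqref{eq:parseval} and \eqref{eq:psihat}. Inserting this in \eqref{eq:Hsmooth}
proves the lemma.
\end{proof}

\subsection{Fluctuations of integer charges}

\begin{lemma}\label{le:integer}
Suppose that the charges in \eqref{eq:v} have sum $N$ and that at most $m$ of them are not
integers. Then, for every $a\ge\eps$,
\[
\int_0^\infty(v-v_*)\dd\nu_a\ge-m\Big(1+\frac14\log\frac d\eps\Big).
\]
\end{lemma}

\begin{proof}
Let $D=v-v_*$, extended to a bounded even function on $\R$.

\emph{Step 1: A pointwise bound.} Write $r/d=j+f$ with $j\in\Z$ and $0\le f<1$. Then
\[
(Q_r-r/d)^2=(Q_r-j)(Q_r-j-1)+(1-2f)(Q_r-j)+f^2 .
\]
The last two terms together have mean $f(1-f)$. Hence
\[
D(r)=\int_0^L(Q_r-j)(Q_r-j-1)\dd t\qquad\text{for }r>0.
\]
The integrand is always at least $-\frac14$, and it is nonnegative wherever $Q_r$ is an
integer. The set where $Q_r$ is not an integer has measure at most $mr$. Therefore
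\begin{equation}\label{eq:pointwise}
D(r)\ge-\frac{m|r|}4 .
\end{equation}
This settles the case $m=0$. For $m>0$, integrating \eqref{eq:pointwise} against $\nu_a$
would diverge, so large $r$ needs a separate argument.

\emph{Step 2: An averaged bound.} Let $\chi(r)=d^{-1}(1-|r|/d)_+$, which has integral one and
satisfies $\hat\chi\ge0$. By \eqref{eq:parseval}, $v(r)=\sum_kc_k(1-\cos kr)$ with $c_k\ge0$.
Thus, for every $s$,
\[
\chi*v(s)=\sum_kc_k\big(1-\hat\chi(k)\cos ks\big)\ge\chi*v(0).
\]
The function $\chi*v_*$ is constant, since $v_*$ has period $d$. With \eqref{eq:pointwise} we
conclude that
\begin{equation}\label{eq:averaged}
\chi*D(s)\ge\chi*D(0)\ge-\frac m4\int_\R|r|\chi(r)\dd r=-\frac{md}{12}.
\end{equation}

\emph{Step 3: Splitting the measure.} Put $R=2a+2d$ and $g(s)=J_a(s+d)\mathbf 1_{s+d>R}$.
The function $J_a$ decreases on $[2a,\infty)$, and $\chi*g$ is supported there. Hence
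$\chi*g\le J_a$ on its support, and $\nu'=\nu_a-(\chi*g)\dd r$ is a positive measure. Moreover,
\[
\int_\R g\dd s=\nu_a((R,\infty))\le\frac1R\le\frac1{2d}.
\]
Since $\chi$ is even and $g(s)=O(s^{-2})$, the first moments of $\chi*g$ and $g$ on $(0,M)$
differ by $o(1)$ as $M\to\infty$. Using \eqref{eq:nu} and $R/a\le4d/\eps$, we get
\[
\int_0^\infty r\dd\nu'(r)=\int_{(0,R]}r\dd\nu_a(r)+d\,\nu_a((R,\infty))
\le\frac\pi2+\log\frac{4d}\eps+\frac12 .
\]
Now \eqref{eq:pointwise} and \eqref{eq:averaged} yield
\[
\int_0^\infty D\dd\nu_a=\int_0^\infty D\dd\nu'+\int_\R g\,(\chi*D)\dd s
\ge-\frac m4\Big(\frac{\pi+1}2+\log\frac{4d}\eps\Big)-\frac m{24}.
\]
The claim follows because $\frac14\big(\frac{\pi+1}2+\log4\big)+\frac1{24}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For the Read--Shockley wall, $v_T=v_*$ for all $T$, and Lemma~\ref{le:reduction} holds with
equality. Hence
\[
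H_*=\frac12\av{\int_0^\infty v_*\dd\nu_{a(T)}}+(\kappa-\kappa_0)N .
\]
For any admissible configuration, the charges $q_i=b_i\cdot(1,T)$ have sum $N$, and $q_i$ is an
integer whenever $b_i\in\Z e_1$. Lemmas~\ref{le:reduction} and~\ref{le:integer} therefore give
\eqref{eq:main}.

Since $e_1$ is a shortest vector of $\Lambda$, each $b\in\Lambda\setminus\{0,e_1\}$ satisfies
\[
|b|^2-b\cdot e_1=\tfrac12\big(|b|^2+|b-e_1|^2-1\big)\ge\tfrac12 .
\]
The quantity $\sum_i|b_i|^2-N=\sum_i(|b_i|^2-b_i\cdot e_1)$ is thus at least $m/2$, and it is
positive unless all $b_i=e_1$. In both cases (i) and (ii), \eqref{eq:main} shows that
$H(X)>H_*$ unless all $b_i=e_1$. In that remaining case there are exactly $N$ dislocations, and
Theorem~\ref{th:periodic} finishes the proof.
\end{proof}

\appendix

\section{An auxiliary kernel}\label{sec:kernel}

\begin{lemma}\label{le:kernel}
Let $\nu_1$ be given by \eqref{eq:nu} with $a=1$. There is a continuous even function
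$\psi:\R\to\R$ such that
\begin{enumerate}
\item[(i)] $\psi(t)=\psi(0)-\int_0^\infty\min\{|t|,r\}\dd\nu_1(r)$;
\item[(ii)] $\psi(0)=1+\log2+\frac\pi4$;
\item[(iii)] for every $\rho\ge1$, the function
$\phi\mapsto\psi(\rho\cos\phi)+\log\frac\rho2+\cos2\phi$ has no Fourier modes of order less
than $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using the principal square root, define the holomorphic function
\[
J(\zeta)=\frac1{\zeta^2}\,\frac{\sqrt{1-\zeta^{-2}}}{1-\frac12\zeta^{-2}},\qquad
\zeta\in\C\setminus[-1,1].
\]
It agrees with $J_1$ on $(1,\infty)$ and satisfies $J(\zeta)=\zeta^{-2}+O(\zeta^{-6})$ at
infinity. There is thus a unique holomorphic $F$ on $\C\setminus[-1,1]$ with
$F''=J-\zeta^{-2}$ and $F=O(\zeta^{-4})$. We set
\[
\psi(\zeta)=-\log|\zeta|+\Re F(\zeta).
\]
This function is harmonic off $[-1,1]$, even, and invariant under conjugation.

In the upper half-plane, $\psi$ is the real part of a second primitive of $J$. The boundary
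values of $J$ on $(-1,1)$ are
\[
J(t+i0)=\frac{2i\sqrt{1-t^2}}{t(2t^2-1)} .
\]
The only points where $J$ is unbounded are the simple poles $0$ and $\pm1/\sqrt2$. Hence the
second primitive is continuous up to the real axis, and $\psi$ extends continuously to $\C$.

The second distributional derivative of $\psi|_\R$ is $\Re J(t+i0)$. On $(-1,1)$ only the poles
contribute to it. The residue at $1/\sqrt2$ is $i/\sqrt2$, which produces the atom
$\frac\pi{\sqrt2}\delta_{1/\sqrt2}$. Thus $\psi''=\nu_1$ on $(0,\infty)$. Since $\psi'\to0$ at
infinity, (i) follows.

For (ii), we let $t\to\infty$ in (i). We have $\psi(t)=-\log t+o(1)$ and
$t\,\nu_1((t,\infty))\to1$. The substitution $r=\cosh s$ gives
\[
\int_{(0,t]}r\dd\nu_1(r)=\frac\pi2+\int_0^{\operatorname{arcosh}t}
\Big(1-\frac1{\cosh2s}\Big)\dd s=\frac\pi2+\log(2t)-\frac\pi4+o(1).
\]
Adding these contributions proves (ii).

Finally, let $\rho\ge1$. The map $\omega\mapsto\frac\rho2(\omega+\omega^{-1})$ sends
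$\{|\omega|>1\}$ into $\C\setminus[-1,1]$. Therefore
\[
h(\omega)=\psi\Big(\frac\rho2(\omega+\omega^{-1})\Big)+\log|\omega|
\]
is harmonic in $\{|\omega|>1\}$ and continuous up to the unit circle. At infinity,
\[
h(\omega)=-\log\frac\rho2-\Re\omega^{-2}+O(|\omega|^{-4}).
\]
This expansion determines the Fourier modes of order less than $4$ of
$h(e^{i\phi})=\psi(\rho\cos\phi)$, which proves (iii).
\end{proof}

\end{document}
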